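# Borel liftings stop at $\aleph_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if Lebesgue measure has a Borel lifting, then $2^{\aleph_0}\le\aleph_2$. We also prove in ZFC that the product measure on $2^{\omega_3}$ has no Baire or Borel lifting. Thus there is a probability space without a lifting. Both bounds are optimal, and both theorems also hold for linear liftings and for the category algebra. They answer questions of Fremlin and Shelah. They also show that the bound $\aleph_2$ in the lifting theorem for algebras with the weak Freese–Nation property cannot be raised. The method gives, in ZFC, a $\sigma$-complete Boolean algebra that is not a quotient of a complete one.

## 1. Introduction

### Background

The Freese–Nation property is a combinatorial approximation to projectivity, that is, to the existence of liftings through quotient maps. Fuchino, Koppelberg and Shelah [9, 10] studied its uncountable versions by means of a game $G_\kappa(A)$.

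A partial order $A$ has the *weak Freese–Nation property* (WFN) if there is a map $f:A\to[A]^{\le\aleph_0}$ such that whenever $a\le b$, some $c\in f(a)\cap f(b)$ satisfies $a\le c\le b$. Such a map gives Player II a winning strategy in $G_{\omega_1}(A)$. Its connection with projectivity is the following theorem, proved by means of tight $\sigma$-filtrations (Koppelberg [16], Geschke [11]; see also [6, §§518, 535]).

> **(P)** Let $\Sigma$ be a $\sigma$-algebra and $\mathcal I$ a $\sigma$-ideal. If $\Sigma/\mathcal I$ has the WFN and has size at most $\aleph_2$, then the quotient map has a *lifting*, that is, a right inverse which is a Boolean homomorphism.

Geschke [11] showed that no complete Boolean algebra of size greater than $\aleph_2$ is tightly $\sigma$-filtered. So this method stops at $\aleph_2$. We show that, for the measure and category algebras, the liftings themselves cease to exist there.

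Write $\mathfrak c=2^{\aleph_0}$. Let $\mathrm{Bor}(2^\kappa)$ be the Borel $\sigma$-algebra of the Cantor cube. Let $\mathrm{Ba}(2^\kappa)$ be the Baire $\sigma$-algebra, which is generated by the clopen sets. From now on $\mathcal I$ is either the ideal of Haar null sets or the ideal of meager sets. A *Borel lifting* is a lifting of $\mathrm{Bor}(2^\kappa)\to\mathrm{Bor}(2^\kappa)/\mathcal I$. It is a *Baire lifting* if its values are Baire sets.

The best previous results for measure are as follows.

* Every complete probability space has a lifting (von Neumann, Maharam [17]).
* Under CH, Lebesgue measure has a Borel lifting (von Neumann and Stone [19]), and $2^\kappa$ has a Baire lifting for $\kappa\le\aleph_2$ (Mokobodzki [18] and Fremlin; see [6, §535]).
* Lebesgue measure has a Borel lifting after $\aleph_2$ Cohen reals are added to a model of CH (Carlson, Frankiewicz and Zbierski [4]).
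* It is consistent that Lebesgue measure has no Borel lifting (Shelah [20]). Burke and Just [2] extended this to Baire liftings of $2^\kappa$, and Burke and Shelah [3] to linear Borel liftings of $2^\kappa$. These are forcing results, obtained in models of $\mathfrak c=\aleph_2$.

Two questions remained open.

1. Can Lebesgue measure have a Borel lifting when $\mathfrak c\ge\aleph_3$? (Fremlin [6, 535Z].)
2. Can every probability space have a lifting? In particular, can $2^\kappa$ have a Baire lifting for every $\kappa$, or even for $\kappa=\aleph_3$? (Fremlin [6, 535Z], Shelah [21, Question 7.5].)

### Results

We answer both questions negatively, even for a weaker notion of lifting. An *additive Borel lifting* assigns to each $a\in\mathrm{Bor}(2^\kappa)/\mathcal I$ a Borel function $L_a:2^\kappa\to[0,1]$ such that:

* $L_1=1$, and $L_{a\vee b}=L_a+L_b$ everywhere whenever $a\wedge b=0$;
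* $L_{[B]}=1_B$ outside a set in $\mathcal I$, for every Borel set $B$.

Every Borel or Baire lifting gives an additive Borel lifting. So does every linear Borel lifting of $L^\infty$, in the usual positive and unital sense of [3].

**Theorem A.** *If $\mathfrak c\ge\aleph_3$, then for no infinite $\kappa$ does $2^\kappa$ have an additive Borel lifting, for measure or for category. In particular, if Lebesgue measure has a Borel lifting, then $2^{\aleph_0}\le\aleph_2$.*

The last sentence follows because there is a measure-preserving Borel isomorphism between $[0,1]$ and $2^\omega$.

**Theorem B.** *If $\kappa\ge\aleph_3$, then $2^\kappa$ has no additive Borel lifting, for measure or for category. In particular, $(2^{\omega_3},\mathrm{Ba}(2^{\omega_3}))$ with the product measure is a probability space with no lifting.*

By the positive results listed above, $\aleph_3$ cannot be lowered in either theorem.

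Dow and Vermeer [5] showed that in Shelah's model the Borel algebra of the unit interval is not a quotient of a complete Boolean algebra. We obtain an example in ZFC.

**Theorem C.** *The $\sigma$-complete Boolean algebra $\mathrm{Ba}(2^{\omega_3})$ is not a quotient of a complete Boolean algebra. Dually, its Stone space is a compact basically disconnected space that embeds in no compact extremally disconnected space. If $\mathfrak c\ge\aleph_3$, the same holds for $\mathrm{Bor}(2^\omega)$.*

Under the weak Freese–Nation property, the lifting problem for Cantor cubes now has a complete answer.

**Corollary.** *Suppose that $\mathcal P(\omega)$ has the WFN, as it does under CH. For infinite $\kappa$, and for either measure or category, the following are equivalent:*

1. *$2^\kappa$ has a Baire lifting;*
2. *$2^\kappa$ has an additive Borel lifting;*
3. *$\max(\kappa,\mathfrak c)\le\aleph_2$.*

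*Proof.* Clearly (1) implies (2). Theorems A and B show that (2) implies (3). Assume (3). The algebra $\mathrm{Ba}(2^\kappa)/\mathcal I\cong\mathrm{Bor}(2^\kappa)/\mathcal I$ has size at most $\kappa^{\aleph_0}\le\aleph_2$. Fuchino, Geschke, Shelah and Soukup [8] proved that, for $\kappa<\aleph_\omega$, this algebra has the WFN whenever $\mathcal P(\omega)$ does. Now (P) gives (1). ∎

Thus, under CH, Player II wins $G_{\omega_1}$ on the measure algebra of $2^{\omega_3}$, and yet that algebra has no Borel lifting. Also, after $\lambda$ Cohen reals are added to a model of CH, Lebesgue measure has a Borel lifting exactly when $\lambda\le\aleph_2$.

### Method and conventions

A lifting allows arbitrary functions to be averaged, near each point, in a Borel way (§2). In §3 we construct a guessing game for twelve players who work in pairs. It has a strategy that succeeds even under small perturbations of the inputs, but every randomized Borel strategy fails generically. Averaging the successful strategy gives a contradiction, provided no pair gains access to the inputs of the other players. For $2^{\omega_3}$, a free set theorem ensures this (§4). For $2^\omega$, we use almost disjoint coding to imitate $\aleph_3$ independent coordinates inside a single real (§§5–6).

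For a finite binary string $s$, let $[s]$ be the corresponding basic clopen subset of $2^\omega$. We use the following standard facts.

* **Sikorski's theorem.** A homomorphism from a subalgebra of a Boolean algebra into a complete Boolean algebra extends to the whole algebra.
* The algebra $\mathrm{Bor}(2^\kappa)/\mathcal I$ is complete. Every set in $\mathcal I$ is contained in the preimage of a null, respectively meager, Borel subset of a countable subproduct. For measure this is Kakutani's completion regularity theorem. For category it follows from the countable chain condition.
* **Kuratowski–Ulam.** If $E$ is second countable, $W$ is any space, and $B\subseteq E\times W$ is meager, then $\{e:(e,w)\in B\}$ is meager for all $w$ outside a meager subset of $W$.

## 2. Local means

A *system of local means* on a topological space $X$ is a family $(\mu_x)_{x\in X}$ of finitely additive probability measures, each defined on **all** subsets of $X$, such that:

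* **(M1)** $\mu_x(U)=1$ for every neighborhood $U$ of $x$;
* **(M2)** $x\mapsto\mu_x(A)$ is Borel for every $A\subseteq X$.

Our results all follow from the next theorem.

**Theorem D.**

**(a)** *The space $2^{\omega_3}$ has no system of local means.*

**(b)** *If $\mathfrak c\ge\aleph_3$, then $2^\omega$ has no system of local means.*

We first carry out the reductions.

**Proposition 2.1.** *Suppose that $\kappa$ is infinite and $2^\kappa$ has an additive Borel lifting. Then $2^\omega$ has a system of local means. If also $\kappa\ge\aleph_3$ and $\mathfrak c\le\aleph_2$, then $2^{\omega_3}$ has one.*

*Proof.* Identify $2^\kappa$ with $\Omega=(2^\omega)^\kappa$, and let $L$ be the lifting. Call $x\in\Omega$ *$\alpha$-good* if
$$L_{[\{x'\,:\,x'_\alpha\in U\}]}(x)=1_U(x_\alpha)\qquad\text{for every clopen }U\subseteq2^\omega .$$
The points that are not $\alpha$-good form a set in $\mathcal I$. Cover it by the preimage of a null, respectively meager, Borel set $N_\alpha\subseteq(2^\omega)^{D_\alpha}$, where $D_\alpha$ is countable and contains $\alpha$.

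By Fubini or Kuratowski–Ulam, there is $y_\alpha\in(2^\omega)^{D_\alpha\setminus\{\alpha\}}$ at which the section of $N_\alpha$ is null, respectively meager. Choose a Cantor set $K_\alpha\subseteq2^\omega$ disjoint from that section. Then every $x$ that extends $y_\alpha$ and has $x_\alpha\in K_\alpha$ is $\alpha$-good.

Suppose that a nonempty set $I\subseteq\kappa$ satisfies
$$D_\alpha\cap I=\{\alpha\}\text{ for all }\alpha\in I,\quad\text{and the }y_\alpha\ (\alpha\in I)\text{ are pairwise compatible.}\tag{1}$$
Choose $y\in(2^\omega)^{\kappa\setminus I}$ extending all these $y_\alpha$, and put
$$X=\{y\}\times\prod_{\alpha\in I}K_\alpha .$$
Every point of $X$ is $\alpha$-good for every $\alpha\in I$. Choose continuous retractions $\rho_\alpha:2^\omega\to K_\alpha$. Define a retraction $\rho:\Omega\to X$ by $\rho(x)=(y,(\rho_\alpha(x_\alpha))_{\alpha\in I})$.

By Sikorski's theorem, the homomorphism $U\mapsto[\rho^{-1}U]$ on the clopen subsets of $X$ extends to a homomorphism $\varphi:\mathcal P(X)\to\mathrm{Bor}(\Omega)/\mathcal I$. Set
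$$\mu_x(A)=L_{\varphi(A)}(x)\qquad(x\in X,\ A\subseteq X).$$
These are finitely additive probability measures satisfying (M2). If $U$ is a clopen neighborhood of $x$ in $X$ depending on a single coordinate $\alpha\in I$, then $\alpha$-goodness gives $\mu_x(U)=1$. Taking finite intersections gives (M1). So $X$ has a system of local means.

A singleton $I$ satisfies (1), and then $X\cong2^\omega$.

Now suppose that $\kappa\ge\aleph_3$ and $\mathfrak c\le\aleph_2$. Then $\aleph_2^{\aleph_0}=\aleph_2$. By the $\Delta$-system lemma, there is a set $I$ of size $\aleph_3$ such that $(D_\alpha)_{\alpha\in I}$ is a $\Delta$-system with a countable root $R$. Remove the elements of $R$ from $I$. There are at most $\mathfrak c$ possibilities for $y_\alpha{\restriction}R$, so we can shrink $I$, keeping its size, to make this restriction constant. Now (1) holds, and $X\cong2^{\omega_3}$. ∎

*Proof of Theorems A and B from Theorem D.* Theorem A follows from Proposition 2.1 and D(b). If $\mathfrak c\ge\aleph_3$, Theorem B follows from Theorem A. Otherwise it follows from Proposition 2.1 and D(a). ∎

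*Proof of Theorem C from Theorem D.* Let $X$ be the cube in question, and let $\chi$ be a homomorphism from a complete Boolean algebra $\mathbb B$ onto $\mathrm{Ba}(X)$. (Recall that $\mathrm{Ba}(2^\omega)=\mathrm{Bor}(2^\omega)$.) The clopen algebra of $X$ is free, so it has a homomorphism $\psi$ into $\mathbb B$ with $\chi\psi(U)=U$ for every clopen $U$. Extend $\psi$ to $\mathcal P(X)$ by Sikorski's theorem. Then $\mu_x(A)=1_{\chi\psi(A)}(x)$ defines a system of local means on $X$, contradicting Theorem D. ∎

## 3. A guessing game

### An inverse limit of finite trees

The following construction is a variant of the finite approximations to the graph $G_0$ of Kechris, Solecki and Todorcevic [15].

Fix $t_n\in2^n$ and $\varepsilon_n\in\{0,1\}$, for $n<\omega$, with this property: for every finite binary string $s$ and every $\varepsilon\in\{0,1\}$, there are arbitrarily large $n$ with $s\subseteq t_n$ and $\varepsilon_n=\varepsilon$.

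We define finite bipartite graphs $T_n$, each of which is a tree. The edges of $T_n$ are named by the strings in $2^n$. Its vertex classes are $V_n^0$ and $V_n^1$, and the edge $s$ has endpoints $\pi_n^0(s)\in V_n^0$ and $\pi_n^1(s)\in V_n^1$.

The tree $T_0$ is a single edge. To form $T_{n+1}$, take two copies of $T_n$ and identify the two copies of the vertex $\pi_n^{\varepsilon_n}(t_n)$. The edge $s$ in copy $b\in\{0,1\}$ is named $s^\frown b$.

Forgetting the copy gives maps $V_{n+1}^\varepsilon\to V_n^\varepsilon$ that send $\pi_{n+1}^\varepsilon(s^\frown b)$ to $\pi_n^\varepsilon(s)$. Let $V^\varepsilon$ be the inverse limit, a compact zero-dimensional metrizable space. Define continuous maps
$$\pi^\varepsilon:2^\omega\to V^\varepsilon,\qquad \pi^\varepsilon(e)=\big(\pi_n^\varepsilon(e{\restriction}n)\big)_{n<\omega}.$$
Let $\mathrm{fl}_n:2^\omega\to2^\omega$ change the digit $e(n)$ and no other. We need two properties.

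**(T1)** *There are maps $d_n:V_n^0\cup V_n^1\to2^n$ such that each $s\in2^n$ equals $d_n(\pi_n^\varepsilon(s))$ for some $\varepsilon$.*

To see this, choose a root of $T_n$. Send each other vertex to the edge leading from it toward the root, and send the root to any edge.

**(T2)** *If $t_n\subseteq e$, then $\pi^{\varepsilon_n}(\mathrm{fl}_n(e))=\pi^{\varepsilon_n}(e)$.*

Indeed, the edges $t_n{}^\frown0$ and $t_n{}^\frown1$ share their $\varepsilon_n$-endpoint in $T_{n+1}$. Two edges with a common endpoint still have one, in the same class, when the same digit is appended to both.

### Players and teams

Let $E=(2^\omega)^3$, with elements $\mathbf e=(e_0,e_1,e_2)$. There are twelve *players*:
$$P=\{(i,j,\varepsilon):i,j\in\{0,1,2\},\ i\ne j,\ \varepsilon\in\{0,1\}\}.$$
For $p=(i,j,\varepsilon)$, put $Z_p=2^\omega\times V^\varepsilon$. The *input* and the *target* of $p$ are
$$z_p(\mathbf e)=(e_i,\pi^\varepsilon(e_j))\in Z_p,\qquad \tau_p(\mathbf e)=e_j .$$

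A *team* is an ordered pair $(p,q)$ of players of the form
$$p=(i,j,\varepsilon),\qquad q=(i,k,\delta)\ \text{ or }\ q=(k,i,\delta),\qquad\text{where }\{i,j,k\}=\{0,1,2\}.$$
There are $48$ teams. The team $(p,q)$ sees the inputs of its two members and tries to guess the target of $p$. Note that $z_q(\mathbf e)$ does not depend on that target.

**Lemma 3.1.** *There are functions $G_{pq}:Z_p\times Z_q\to2^\omega$, one for each team, with the following property. For every $\mathbf e\in E$ and $l<\omega$, the point $(z_p(\mathbf e))_{p\in P}$ has a neighborhood in $\prod_pZ_p$ in which every point $\xi$ satisfies*
$$G_{pq}(\xi_p,\xi_q){\restriction}l=\tau_p(\mathbf e){\restriction}l\qquad\text{for some team }(p,q).$$

No measurability is claimed for the functions $G_{pq}$.

*Proof.* For $\xi\in\prod_pZ_p$ write $\xi_p=(u_p,v_p)$. Call $\xi$ *$n$-coherent* if there are $s_0,s_1,s_2\in2^n$ such that
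$$u_p{\restriction}n=s_i\quad\text{and}\quad v_p(n)=\pi_n^\varepsilon(s_j)\qquad\text{for all }p=(i,j,\varepsilon)\in P.$$
These strings are unique, and their restrictions witness coherence at all lower levels. Every $\xi$ is $0$-coherent.

Let $(p,q)$ be a team with $p=(i,j,\varepsilon)$. Say that it *agrees at level $n$* if

* $u_p{\restriction}n=u_q{\restriction}n$, in the case $q=(i,k,\delta)$;
* $\pi_n^\delta(u_p{\restriction}n)=v_q(n)$, in the case $q=(k,i,\delta)$.

Agreement depends only on $(\xi_p,\xi_q)$. It always holds at level $0$, and it passes to lower levels. If $\xi$ is $n$-coherent, then all teams agree at level $n$.

For $N<\omega$, let $m=m_{pq}^N$ be the largest level $\le N$ at which the team agrees, and put
$$G^N_{pq}(\xi_p,\xi_q)=d_m(v_p(m))^\frown000\cdots .$$

Fix $\xi$ and $N$. Let $n\le N$ be largest such that $\xi$ is $n$-coherent, with witnesses $s_0,s_1,s_2$.

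*Claim. There are $i\ne j$ such that, for each $\varepsilon$, there is a team $(p,q)$ with $p=(i,j,\varepsilon)$ and $m_{pq}^N=n$.*

This is clear if $n=N$. Suppose $n<N$. It suffices to find such teams that disagree at level $n+1$.

*Case 1: for some $i$, the four strings $u_p{\restriction}(n+1)$, where $p$ has first index $i$, are not all equal.* Group these strings into two pairs according to the second index of $p$. If the strings in one of the pairs differ, call its second index $k$ and the other second index $j$. Otherwise name the two second indices $j,k$ in either order. In both situations, each string in the $j$-pair differs from some string in the $k$-pair. So each player $(i,j,\varepsilon)$ disagrees at level $n+1$ with some player $(i,k,\delta)$.

*Case 2: for each $i$, these four strings have a common value $s_i'$.* Since $\xi$ is not $(n+1)$-coherent, some $q=(k,i,\delta)$ satisfies $v_q(n+1)\ne\pi_{n+1}^\delta(s_i')$. Let $j$ be the remaining index. Both $(i,j,0)$ and $(i,j,1)$ disagree with $q$ at level $n+1$. This proves the claim.

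Take $i,j$ from the claim. By (T1), choose $\varepsilon$ with $d_n(\pi_n^\varepsilon(s_j))=s_j$. For the corresponding team, $G^N_{pq}(\xi_p,\xi_q)$ extends $s_j$.

Now fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$, and define $G_{pq}=\lim_{N\to\mathcal U}G_{pq}^N$ pointwise. Given $\mathbf e$ and $l$, consider the set of $\xi$ that are $l$-coherent with witnesses $e_0{\restriction}l,e_1{\restriction}l,e_2{\restriction}l$. It is an open neighborhood of $(z_p(\mathbf e))_p$. For $\xi$ in this set and each $N\ge l$, we have shown that some team satisfies
$$G^N_{pq}(\xi_p,\xi_q){\restriction}l=\tau_p(\mathbf e){\restriction}l .$$
A single team does so for $\mathcal U$-many $N$, and this team is as required. ∎

Fix these functions $G_{pq}$. Each $Z_p$ is nonempty, compact, metrizable, zero-dimensional and without isolated points. **From now on we identify each $Z_p$ with $2^\omega$** by a fixed homeomorphism.

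### Averaged guesses

A *Borel kernel* on a space $Y$ is a family $(\nu_y)_{y\in Y}$ of countably additive Borel probability measures on $2^\omega$ such that $y\mapsto\nu_y([s])$ is Borel for each finite string $s$.

Suppose that $(\mu_x)$ is a system of local means on $X$ and that $f:X\to2^\omega$ is any function. By compactness of $2^\omega$, there is a unique Borel probability measure $f_*\mu_x$ such that
$$(f_*\mu_x)([s])=\mu_x(f^{-1}[s])\qquad\text{for all }s.$$
By (M2), $x\mapsto f_*\mu_x$ is a Borel kernel.

**Lemma 3.2.** *Let $(\mu_x)$ be a system of local means on $X$. Fix $x\in X$ and $\mathbf e\in E$. Suppose that functions $\zeta_p:X\to2^\omega$, for $p\in P$, are continuous at $x$ and satisfy $\zeta_p(x)=z_p(\mathbf e)$. Then for some team $(p,q)$,*
$$\big(G_{pq}(\zeta_p,\zeta_q)_*\mu_x\big)(\{\tau_p(\mathbf e)\})\ge\tfrac1{48}.$$

*Proof.* Write $f_{pq}=G_{pq}(\zeta_p,\zeta_q)$. By Lemma 3.1 and continuity at $x$, for each $l$ the $48$ sets $f_{pq}^{-1}[\tau_p(\mathbf e){\restriction}l]$ cover a neighborhood of $x$. By (M1),
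$$\sum_{(p,q)}\big((f_{pq})_*\mu_x\big)([\tau_p(\mathbf e){\restriction}l])\ge1 .$$
Let $l\to\infty$. ∎

**Lemma 3.3.** *Let $(p,q)$ be a team, and let $W$ be a space such that $E\times W$ is a Baire space. Let $\nu$ be a Borel kernel on $E\times W$ such that $\nu_{\mathbf e,w}$ depends only on $(z_p(\mathbf e),z_q(\mathbf e),w)$. Then the set*
$$B=\{(\mathbf e,w):\nu_{\mathbf e,w}(\{\tau_p(\mathbf e)\})\ge\tfrac1{48}\}$$
*is meager.*

*Proof.* The set $B$ is Borel, because
$$B=\bigcap_l\bigcup_{s\in2^l}\{(\mathbf e,w):s\subseteq\tau_p(\mathbf e),\ \nu_{\mathbf e,w}([s])\ge\tfrac1{48}\}.$$
So it has the Baire property. Let $p=(i,j,\varepsilon)$, and write $E\times W=2^\omega\times W'$, where the first coordinate is $e_j$. If $B$ is not meager, it is comeager in some nonempty open box $[s]\times O$.

Choose $n_1<\dots<n_{48}$ such that $\varepsilon_{n_r}=\varepsilon$ for all $r$ and
$$s\subseteq t_{n_1}\subseteq\dots\subseteq t_{n_{48}} .$$
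Each map $\mathrm{fl}_{n_r}\times\mathrm{id}$ is a homeomorphism of $[s]\times O$ onto itself. Since the space is Baire, there is a point $(e,w')\in[t_{n_{48}}]\times O$ such that all the $49$ points
$$(e,w'),\ (\mathrm{fl}_{n_1}(e),w'),\ \dots,\ (\mathrm{fl}_{n_{48}}(e),w')$$
belong to $B$. By (T2), these points give the same value of $z_p$. They also give the same values of $z_q$ and $w$. Hence the kernel assigns the same probability measure to all of them. This measure has $49$ distinct atoms, each of mass at least $1/48$, which is impossible. ∎

## 4. Free sets and the cube $2^{\omega_3}$

The next lemma is due to Hajnal and Máté [12]. We include a proof.

**Lemma 4.1.** *Let $F:[\omega_3]^2\to[\omega_3]^{\le\aleph_0}$ and $n<\omega$. There are distinct $\alpha_1,\dots,\alpha_n<\omega_3$ that are free for $F$, meaning that $\alpha_l\notin F(\{\alpha_i,\alpha_j\})$ whenever $i,j,l$ are distinct.*

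*Proof.* We first recall that for every $f:\omega_2\to[\omega_2]^{\le\aleph_0}$ there is a set $S$ of size $\aleph_2$ such that $\eta\notin f(\xi)$ for all distinct $\xi,\eta\in S$. Indeed, Fodor's lemma, applied to the ordinals of cofinality $\omega_1$, gives $\gamma<\omega_2$ and stationarily many $\xi>\gamma$ with $f(\xi)\cap\xi\subseteq\gamma$. Let $S$ be the range of an increasing $\omega_2$-sequence of such ordinals, each lying above the $f$-images of the earlier ones.

Recursively choose disjoint sets $J_1,\dots,J_n\subseteq\omega_3$ of size $\aleph_2$ such that $J_l$ misses $F(\{\alpha,\beta\})$ for all distinct $\alpha,\beta\in\bigcup_{i<l}J_i$.

For $j=n,n-1,\dots,1$ in turn, choose $\alpha_j\in J_j$. Then shrink $J_1,\dots,J_{j-1}$, keeping their size, so that
$$\beta\notin F(\{\alpha,\alpha_j\})\qquad\text{for all distinct }\alpha,\beta\in\bigcup_{i<j}J_i .\tag{2}$$
To do this, enumerate $J_i=\{a_{i,\xi}:\xi<\omega_2\}$ without repetitions, and apply the first paragraph to
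$$f(\xi)=\{\eta:a_{i',\eta}\in F(\{a_{i,\xi},\alpha_j\})\text{ for some }i,i'<j\}.$$
In the resulting set $S$ choose disjoint subsets $S_i$ of size $\aleph_2$, for $i<j$. Replace $J_i$ by $\{a_{i,\xi}:\xi\in S_i\}$.

Let $i<j$ and $l\ne i,j$. If $l>j$, then $\alpha_l\notin F(\{\alpha_i,\alpha_j\})$ by the initial choice of $J_l$. If $l<j$, the same follows from (2). ∎

The idea of passing to free coordinates in order to control the dependence of a lifting also appears in [6, §535].

*Proof of Theorem D(a).* Suppose that $X=(2^\omega)^{\omega_3}$ has a system of local means $(\mu_x)$.

Fix a team $(p,q)$ and distinct $\alpha,\beta<\omega_3$. Let $\nu_x^{pq\alpha\beta}=f_*\mu_x$, where $f(x')=G_{pq}(x'_\alpha,x'_\beta)$. Put $W=(2^\omega)^{\omega_3\setminus\{\alpha,\beta\}}$. For $(\mathbf e,w)\in E\times W$, let $\iota(\mathbf e,w)\in X$ be the extension of $w$ with value $z_p(\mathbf e)$ at $\alpha$ and value $z_q(\mathbf e)$ at $\beta$. The map $\iota$ is continuous, so by Lemma 3.3 the set
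$$B^{pq\alpha\beta}=\{(\mathbf e,w):\nu^{pq\alpha\beta}_{\iota(\mathbf e,w)}(\{\tau_p(\mathbf e)\})\ge\tfrac1{48}\}$$
is meager in the Cantor cube $E\times W$. Hence there are a countable set $D=D^{pq\alpha\beta}\subseteq\omega_3\setminus\{\alpha,\beta\}$ and a meager set $M^{pq\alpha\beta}\subseteq E\times(2^\omega)^D$ such that
$$(\mathbf e,w)\in B^{pq\alpha\beta}\ \Longrightarrow\ (\mathbf e,w{\restriction}D)\in M^{pq\alpha\beta}.\tag{3}$$

Let $F(\{\alpha,\beta\})$ be the union of the sets $D^{pq\alpha\beta}\cup D^{pq\beta\alpha}$ over all teams. By Lemma 4.1, choose twelve distinct ordinals $\alpha_p$, for $p\in P$, that are free for $F$. Put $J=\omega_3\setminus\{\alpha_p:p\in P\}$. Then $D^{pq\alpha_p\alpha_q}\subseteq J$ for every team.

Each of the $48$ sets $M^{pq\alpha_p\alpha_q}$ has a meager preimage in $E\times(2^\omega)^J$. Choose $(\mathbf e,y)$ outside all these preimages. Extend $y$ to $x\in X$ by setting $x_{\alpha_p}=z_p(\mathbf e)$ for all $p$. By (3), every team satisfies
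$$\nu_x^{pq\alpha_p\alpha_q}(\{\tau_p(\mathbf e)\})<\tfrac1{48}.$$
This contradicts Lemma 3.2, applied to the coordinate maps $\zeta_p(x')=x'_{\alpha_p}$. ∎

## 5. Many coordinates inside one real

In this section and the next, assume $\mathfrak c\ge\aleph_3$.

Fix infinite sets $A_\alpha\subseteq\omega$, for $\alpha<\omega_3$, with pairwise finite intersections. Partition each $A_\alpha$ into two infinite sets $A_\alpha^0$ and $A_\alpha^1$.

For a finite or infinite sequence $h$ with entries in $\omega+1$, define a binary sequence $\operatorname{key}_\alpha(h)$ as follows. Read the entries of $h$ in order. Write $b$ for each entry that lies in $A_\alpha^b$, and ignore all other entries. If $h$ is infinite but only finitely many digits are written, pad the result with zeros.

Give $\omega+1$ its compact order topology. The map $\operatorname{key}_\alpha:(\omega+1)^\omega\to2^\omega$ is Borel. It is continuous at every $h\in\omega^\omega$ that has infinitely many entries in $A_\alpha$. For a tuple $\bar\alpha$, write $\operatorname{key}_{\bar\alpha}(h)$ for the corresponding tuple of keys.

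We shall show that, with respect to any given meager set, all but countably many of the keys can be made to behave as if they were generic over $h$. The technique is Hathaway's coding with tree Hechler forcing [13], developed further in [7, 14]. It uses the rank analysis of Baumgartner and Dordal [1]. We prove the version we need.

### The Hechler topology

A *condition* is a pair $(s,g)$, where $s\in\omega^{<\omega}$ and $g:\omega^{<\omega}\to\omega$. We call $s$ its *stem*. A condition $(t,g')$ *extends* $(s,g)$ if
$$t\supseteq s,\qquad g'\ge g,\qquad t(n)\ge g(t{\restriction}n)\ \text{ for }|s|\le n<|t| .$$
Put
$$[s,g]=\{h\in\omega^\omega:s\subseteq h\text{ and }h(n)\ge g(h{\restriction}n)\text{ for all }n\ge|s|\}.$$
If $h\in[s,g]\cap[s',g']$ and $n\ge|s|,|s'|$, then $(h{\restriction}n,\max(g,g'))$ extends both conditions, and its set contains $h$. So the sets $[s,g]$ form a base for a topology on $\omega^\omega$ that is finer than the usual one. Call this space $H$.

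Consider a sequence of conditions, each extending the previous one, whose stems have unbounded length. The union of the stems lies in all the corresponding sets $[s,g]$. The usual nested-set argument therefore shows that $H\times Y$ is a Baire space for every compact metrizable $Y$.

Call a set $\mathcal D$ of conditions *dense open* if it is closed under extension and every condition has an extension in $\mathcal D$.

**Lemma 5.1.** *For every dense open set $\mathcal D$ of conditions there is a countable set $C(\mathcal D)\subseteq\omega_3$ with the following property. If $\Delta\subseteq\omega_3\setminus C(\mathcal D)$ is finite, then every condition has an extension in $\mathcal D$ whose new stem entries all lie outside $\bigcup_{\alpha\in\Delta}A_\alpha$.*

*Proof.* Give a stem $t$ rank $0$ if $(t,g)\in\mathcal D$ for some $g$. Recursively, give a stem $t$ that is not yet ranked the rank $\xi>0$ if infinitely many of the stems $t^\frown n$ have rank less than $\xi$.

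Every stem receives a rank. To see this, note that an unranked stem has only finitely many ranked immediate successors. Choose $g$ such that $t^\frown n$ is unranked whenever $t$ is unranked and $n\ge g(t)$. If some $s$ were unranked, every extension of $(s,g)$ would have an unranked stem. Then none would belong to $\mathcal D$, a contradiction.

For $t$ of positive rank, the set
$$S_t=\{n:\operatorname{rank}(t^\frown n)<\operatorname{rank}(t)\}$$
is infinite. If $S_t\cap A_\alpha$ is infinite for some $\alpha$, choose one such $\alpha$ and call it $\alpha(t)$. Let $C(\mathcal D)$ be the set of all chosen ordinals.

Let $\Delta$ be finite and disjoint from $C(\mathcal D)$. Then $S_t\setminus\bigcup_{\alpha\in\Delta}A_\alpha$ is infinite for every $t$ of positive rank. Indeed, if $\alpha(t)$ is defined, this set contains all but finitely many elements of $S_t\cap A_{\alpha(t)}$. Otherwise it contains all but finitely many elements of $S_t$.

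Start with a condition $(s,g)$. As long as the current stem $t$ has positive rank, append an entry $n\ge g(t)$ from $S_t\setminus\bigcup_{\alpha\in\Delta}A_\alpha$. The rank decreases, so after finitely many steps we reach a stem $t$ of rank $0$. Choose $g'$ with $(t,g')\in\mathcal D$. Then $(t,\max(g,g'))$ is the required extension. ∎

**Lemma 5.2.** *Fix $m\ge1$. To each meager set $M\subseteq H\times(2^\omega)^m$ one can assign a countable set $C(M)\subseteq\omega_3$ so that the following holds.*

*Let $\Gamma\subseteq\omega_3$ be finite, and let $M_1,\dots,M_R$ be meager subsets of $H\times(2^\omega)^m$, where $R\ge1$. For each $r$, let $\bar\alpha_r$ be an $m$-tuple of distinct elements of $\Gamma\setminus C(M_r)$. Then there is $h\in\omega^\omega$ such that:*

1. *$h$ has infinitely many entries in $A_\alpha$ for every $\alpha\in\Gamma$;*
2. *$(h,\operatorname{key}_{\bar\alpha_r}(h))\notin M_r$ for $r=1,\dots,R$.*

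*Proof.* Given $M$, choose dense open sets $O_l^M\subseteq H\times(2^\omega)^m$, for $l<\omega$, whose intersection misses $M$. For an $m$-tuple $\bar u$ of finite binary strings, write $[\bar u]$ for the corresponding box in $(2^\omega)^m$.

Let $\mathcal D^M_{l,\bar u}$ be the set of conditions $(s,g)$ such that
$$[s,g]\times[\bar v]\subseteq O_l^M\qquad\text{for some }\bar v\text{ extending }\bar u\text{ coordinatewise.}$$
This set is closed under extension. It is dense because $O_l^M$ is open and meets every box $[s,g]\times[\bar u]$. Put
$$C(M)=\bigcup_{l,\bar u}C(\mathcal D^M_{l,\bar u}).$$

Now let $\Gamma$, the sets $M_r$ and the tuples $\bar\alpha_r$ be given. For any condition $(s,g)$, any $\alpha\in\Gamma$ and any digit $b$, we can extend the condition by appending an entry
$$n\in A_\alpha^b\setminus\bigcup_{\beta\in\Gamma\setminus\{\alpha\}}A_\beta,\qquad n\ge g(s).$$
This appends $b$ to the $\alpha$-key of the stem and leaves the other keys indexed by $\Gamma$ unchanged. Call this operation *writing a digit*.

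We build a sequence of successively extending conditions in $\omega$ stages, with one stage for each pair $(r,l)$. At the stage for $(r,l)$, let $(s,g)$ be the current condition and put $\bar u=\operatorname{key}_{\bar\alpha_r}(s)$.

* By Lemma 5.1, extend to $(s',g')\in\mathcal D^{M_r}_{l,\bar u}$ without changing the keys indexed by $\bar\alpha_r$.
* Choose $\bar v$ extending $\bar u$ with $[s',g']\times[\bar v]\subseteq O_l^{M_r}$. Write digits until the keys indexed by $\bar\alpha_r$ equal $\bar v$.
* Write one more digit on each key indexed by $\Gamma$.

Let $h$ be the union of the stems. The third step ensures conclusion 1. The stage for $(r,l)$ ensures that $h\in[s',g']$ and $\operatorname{key}_{\bar\alpha_r}(h)\in[\bar v]$. Hence $(h,\operatorname{key}_{\bar\alpha_r}(h))\in O_l^{M_r}$ for all $r$ and $l$, which gives conclusion 2. ∎

## 6. Proof of Theorem D(b)

The space
$$X=(\omega+1)^\omega\times(2^\omega)^P$$
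is homeomorphic to $2^\omega$. Suppose that it has a system of local means $(\mu_x)$.

Let $+$ denote coordinatewise addition modulo $2$ on $2^\omega$. For $p\in P$ and $\alpha<\omega_3$, define $\zeta_{p,\alpha}:X\to2^\omega$ by
$$\zeta_{p,\alpha}(h,w)=w_p+\operatorname{key}_\alpha(h).$$
One may think of $w_p$ as the input of player $p$, encrypted with the $\alpha$-key.

**Step 1: a meager set for each team and each pair of keys.** Fix a team $(p,q)$ and distinct $\alpha,\beta<\omega_3$. Define a Borel kernel on $X$ by
$$\nu_x^{pq\alpha\beta}=G_{pq}(\zeta_{p,\alpha},\zeta_{q,\beta})_*\mu_x .$$
Put $Y_{pq}=(2^\omega)^{P\setminus\{p,q\}}$. Define $\iota:E\times H\times Y_{pq}\to X$ by $\iota(\mathbf e,h,y)=(h,w)$, where
$$w_p=z_p(\mathbf e)+\operatorname{key}_\alpha(h),\qquad w_q=z_q(\mathbf e)+\operatorname{key}_\beta(h),\qquad w_r=y_r\quad(r\ne p,q).$$
This map is Borel, and it depends on $\mathbf e$ only through $z_p(\mathbf e)$ and $z_q(\mathbf e)$. Apply Lemma 3.3 with $W=H\times Y_{pq}$. It shows that
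$$B^{pq\alpha\beta}=\{(\mathbf e,h,y):\nu^{pq\alpha\beta}_{\iota(\mathbf e,h,y)}(\{\tau_p(\mathbf e)\})\ge\tfrac1{48}\}$$
is meager in $E\times H\times Y_{pq}$.

The map
$$\sigma_{pq}(\mathbf e,h,y)=\big(\mathbf e,\ h,\ (y_r+z_r(\mathbf e))_{r\ne p,q}\big)$$
is a homeomorphism of this space, so $\sigma_{pq}^{-1}(B^{pq\alpha\beta})$ is also meager. By Kuratowski–Ulam, there is a meager set $M^{pq\alpha\beta}\subseteq H\times Y_{pq}$ such that
$$(h,y)\notin M^{pq\alpha\beta}\ \Longrightarrow\ \{\mathbf e:\sigma_{pq}(\mathbf e,h,y)\in B^{pq\alpha\beta}\}\text{ is meager in }E.\tag{4}$$

**Step 2: choosing the keys.** Identify each $Y_{pq}$ with $(2^\omega)^{10}$ by ordering its coordinates. Using Lemma 5.2, put
$$F(\{\alpha,\beta\})=\bigcup_{(p,q)}\big(C(M^{pq\alpha\beta})\cup C(M^{pq\beta\alpha})\big).$$
These sets are countable. By Lemma 4.1, choose distinct ordinals $\alpha_p$, for $p\in P$, that are free for $F$. For each team $(p,q)$, the ten ordinals $\alpha_r$ with $r\ne p,q$ lie outside $C(M^{pq\alpha_p\alpha_q})$.

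By Lemma 5.2, there is $h\in\omega^\omega$ with infinitely many entries in every $A_{\alpha_p}$ such that, for every team,
$$(h,y^{pq})\notin M^{pq\alpha_p\alpha_q},\qquad\text{where }y^{pq}=(\operatorname{key}_{\alpha_r}(h))_{r\ne p,q}.$$

**Step 3: choosing the inputs.** By (4) and the Baire category theorem, there is $\mathbf e\in E$ such that
$$\sigma_{pq}(\mathbf e,h,y^{pq})\notin B^{pq\alpha_p\alpha_q}\qquad\text{for all 48 teams.}\tag{5}$$
Put
$$x=\Big(h,\ \big(z_r(\mathbf e)+\operatorname{key}_{\alpha_r}(h)\big)_{r\in P}\Big)\in X .$$
For each team, the map $\iota$ associated with $(p,q,\alpha_p,\alpha_q)$ sends $\sigma_{pq}(\mathbf e,h,y^{pq})$ to this same point $x$. So (5) says that
$$\nu_x^{pq\alpha_p\alpha_q}(\{\tau_p(\mathbf e)\})<\tfrac1{48}\qquad\text{for every team.}$$

On the other hand, $\zeta_{p,\alpha_p}(x)=z_p(\mathbf e)$ for every $p$. Each $\zeta_{p,\alpha_p}$ is continuous at $x$, because $h\in\omega^\omega$ has infinitely many entries in $A_{\alpha_p}$. This contradicts Lemma 3.2. ∎

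This completes the proofs of Theorems A, B and C.

## 7. The remaining case

Lebesgue measure has a Borel lifting if $\mathfrak c=\aleph_1$, and it has none if $\mathfrak c\ge\aleph_3$. If $\mathfrak c=\aleph_2$, both possibilities are consistent [4, 20]. So the relation between the size of the continuum and the existence of a Borel lifting is now fully determined.

We do not know whether the existence of a Borel lifting implies that $\mathcal P(\omega)$ has the weak Freese–Nation property. If it does, then by the Corollary a Borel lifting exists exactly when $\mathfrak c\le\aleph_2$ and $\mathcal P(\omega)$ has that property.
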